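# THE SHARP RANGE OF THE HOMOTOPY PRINCIPLE FOR HOLOMORPHIC SUBMERSIONS TO OKA MANIFOLDS

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

In 2003 Forstnerič showed that the only obstruction to a holomorphic submersion from a Stein manifold $X$ to $\mathbb C^q$, $q<\dim X$, is the obvious one on the tangent bundle [F1, Theorem II]. The natural targets for results of this kind are the *Oka manifolds*: those $Y$ for which every holomorphic map from a compact convex set in any $\mathbb C^m$ to $Y$ is a uniform limit of entire maps. One would expect the theorem to hold for every Oka target of dimension $q<\dim X$. We determine exactly when it does.

A *formal submersion* $X\to Y$ is a continuous map $f$ together with a surjective complex vector bundle map $\theta\colon TX\to f^*TY$. We say that the *homotopy principle holds for $Y$ in dimension $n$* if the following is true for every Stein $n$-manifold $X$.

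- Every formal submersion $(f,\theta)$ is homotopic to $(F,dF)$ for a holomorphic submersion $F\colon X\to Y$.
- If $f$ is holomorphic and $\theta=df$ near a compact $\mathcal O(X)$-convex set $K$, then $F$ can be taken arbitrarily close to $f$ on $K$.

**THEOREM I.** *Let $1\le q\le n$ and $n\ge2$. The homotopy principle holds in dimension $n$ for all $q$-dimensional Oka manifolds if and only if $2n\ge 3q$. If $2n<3q$, some $q$-dimensional Oka manifold admits no holomorphic submersion from $\mathbb C^n$ at all.*

The first failure with $q<n$ is an Oka threefold which receives no submersion from $\mathbb C^4$. We also find all the ranges that occur for individual targets.

**THEOREM II.** *For every Oka manifold $Y$ of dimension $q\ge 2$ there is an integer $\sigma(Y)$ such that, for $n\ge q$, the homotopy principle holds for $Y$ in dimension $n$ precisely when $n\ge\sigma(Y)$. The values of $\sigma$ on $q$-dimensional Oka manifolds are exactly*
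$$q,\ q+1,\ \dots,\ \lceil 3q/2\rceil .$$

The equality $\sigma(\mathbb C^q)=q$ contains the theorem of [F1]. It also contains the immersion of parallelizable Stein $n$-manifolds in $\mathbb C^n$, recently obtained in [Eq], for which we claim no novelty.

General targets were studied in [F2]. There the homotopy principle was reduced to an approximation property $S_n$ on convex sets. This property was verified, for $n>q$, for projective spaces, Grassmannians, tori and related manifolds. Problem 2 of [F2] asks whether $S_n$ implies $S_m$ for $m>n$, and Corollary 2.2 below shows that it does. Problem 1 of [F2] asks whether subelliptic manifolds satisfy $S_n$ for all $n>q$. Theorem I gives a negative answer for the larger class of Oka manifolds.

The positive part of Theorem I adapts to submersions the local-to-global method of OpenAI [OAI], developed further by An, Du, Guo, Wang and Xie [AD] for maps with no rank condition. Thin polynomial coordinates, planar extension, removal of real faces and propagation along discs all come from these papers.

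The main point of the present paper is the optimality. We blow down infinitely many hypersurfaces in a Fatou–Bieberbach domain. Each blow-down carries a Chern class obstruction which survives small perturbations. The obstructions are then made unavoidable, in the manner of Rosay and Rudin [RR].

Our examples are not compact, and we leave the following question open.

*Problem.* Can $\sigma(Y)>\dim Y+1$ hold for an Oka manifold which is compact, Stein, or subelliptic?

## 2. The main results

We write $\mathbb D$ for the unit disc, $\mathbb B^q$ for the unit ball in $\mathbb C^q$, and $\|\cdot\|$ for the maximum norm. Manifolds are connected, and maps are holomorphic unless stated otherwise. A map on a compact set is understood to be defined near that set.

We use the following standard fact [F3]. If $K\subset\mathbb C^m$ is compact and convex and $h\colon K\to Y^q$, then there is a map $H\colon K\times\{0\}\to Y$, defined near $K\times\{0\}\subset \mathbb C^m\times\mathbb C^q$, with $H(z,0)=h(z)$ and $\partial_wH(z,w)$ invertible. We call $H$ a *local spray* around $h$.

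*1. A local criterion.* A submersion $f\colon K\to Y$ on a compact set $K\subset\mathbb C^n$ is *extendable on $K$* if, for every closed ball $L\supset K$, it is a uniform limit on $K$ of submersions $L\to Y$. By [F2, Theorem 2.1], for $n\ge\dim Y$ the homotopy principle holds for $Y$ in dimension $n$ if and only if all submersions on compact convex subsets of $\mathbb C^n$ are extendable.

We say that $Y$ has *Property $LS_n$* if every $y\in Y$ equals $h(0)$ for some submersion $h$ which is extendable on a closed ball around $0\in\mathbb C^n$.

**THEOREM 2.1.** *Let $n\ge\max\{2,\dim Y\}$. The homotopy principle holds for $Y$ in dimension $n$ if and only if $Y$ has Property $LS_n$.*

**COROLLARY 2.2.** *If the homotopy principle holds for $Y$ in a dimension $n\ge\dim Y$, then it holds in all higher dimensions, and $Y$ is an Oka manifold. It holds for $\mathbb C^q$ whenever $n\ge\max\{2,q\}$.*

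*Proof.* Composing with a projection shows that $LS_n$ implies $LS_{n+1}$. A local spray around a map $h\colon K\to Y$ is a submersion, and we may add dummy variables to it. Hence it can be approximated on $K\times\{0\}$ by entire submersions, and so $Y$ is Oka. For $\mathbb C^q$, affine projections give $LS_n$. ∎

*2. Oka targets.*

**THEOREM 2.3.** *An Oka manifold of dimension $q$ has Property $LS_n$ whenever $2n\ge3q$.*

**THEOREM 2.4.** *Let $q\ge2$ and $0\le k<q/2$. There is a complex manifold $Y$ of dimension $q$ such that*

*(a) there is no submersion $\mathbb C^n\to Y$ with $n\le q+k$;*

*(b) $Y$ has Property $LS_{q+k+1}$.*

By Theorem 2.1 and Corollary 2.2, this $Y$ is an Oka manifold with $\sigma(Y)=q+k+1$. As $k$ varies, these numbers run from $q+1$ to $\lceil 3q/2\rceil$. Since $\mathbb C^n$ admits a formal submersion to $Y$ for every $n\ge q$, Theorems I and II follow.

*3. Outline of the proofs.* Theorem 2.1 is proved in Sect. 3. In Sect. 4 we turn a generic map $h\colon\mathbb C^q\to Y$ into a submersion by adding one variable for each generator of the cokernel of $dh$, and $\lceil q/2\rceil$ generators suffice. Sects. 5 and 6 construct targets in which every sufficiently large map needs $k+1$ generators.

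## 3. Approximation of submersions on convex sets

**LEMMA 3.1.** *Let $A,B\subset\mathbb C^n$ be compact sets such that $A\cup B$ and $C=A\cap B$ have bases of Stein neighborhoods and $\overline{A\setminus B}\cap\overline{B\setminus A}=\emptyset$. Fix open neighborhoods $\tilde A$, $\tilde B$ and $\tilde C\subset\tilde A\cap\tilde B$ of $A$, $B$ and $C$. There are neighborhoods $A'\supset A$ and $D'\supset A\cup B$ with the following property. If $f\colon\tilde A\to Y$ and $g_\nu\colon\tilde B\to Y$ are submersions and $g_\nu\to f$ uniformly on $\tilde C$, then there are submersions $f_\nu\colon D'\to Y$, for large $\nu$, which converge to $f$ uniformly on $A'$.*

*Proof.* We may take $\tilde C$ Stein. Choose a holomorphic subbundle of $\tilde C\times\mathbb C^n$ complementary to $\ker df$. By the implicit function theorem it has sections $c_\nu\to0$, over a fixed smaller neighborhood of $C$, such that $g_\nu(x+c_\nu(x))=f(x)$.

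By the splitting lemma [F1, Theorem 4.1] we have $\mathrm{id}+c_\nu=\beta_\nu\circ\alpha_\nu^{-1}$ near $C$. Here $\alpha_\nu$ and $\beta_\nu$ are biholomorphic on fixed neighborhoods of $A$ and $B$, and they tend to the identity. The submersions $f\circ\alpha_\nu$ and $g_\nu\circ\beta_\nu$ agree near $C$, and together they define $f_\nu$. ∎

Fix $0<r<1<s$ and $n\ge2$. For $m\in\mathbb N$ put
$$\xi_j=x_j+x_{j+1}^m\quad(j<n),\qquad \xi_n=x_n .$$
Let $\phi_m\colon\xi\mapsto x$ be the inverse automorphism of $\mathbb C^n$, and set
$$Z_m=\{x\in\mathbb C^n: |\xi_j(x)|\le r\ \text{ for } j<n\}.$$
Both $\phi_m$ and $\phi_m^{-1}$ tend to the identity on $r\overline{\mathbb D}{}^n$ as $m\to\infty$.

**LEMMA 3.2.** *Let $\delta=(1-r)/4$ and $j\ge 2$. The following hold uniformly as $m\to\infty$.*

*(a) On $Z_m$ we have $|x_j|\le1+o(1)$ where $|x_1|\le s$, and $|x_j|\ge1-o(1)$ where $|x_1|\ge1$.*

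*(b) If $\Gamma\subset Z_m\cap\{1\le|x_1|\le s\}$ is connected and $x_1(\Gamma)$ has diameter at most $\delta$, then $x_j(\Gamma)$ has diameter $o(1)$.*

*Proof.* Part (a) follows inductively from $|x_j|-r\le|x_{j+1}|^m\le|x_j|+r$.

For (b), suppose that $x_j(\Gamma)$ has diameter at most $\delta$. Then $x_{j+1}^m=\xi_j-x_j$ stays, on $\Gamma$, in a disc of radius $r+\delta=1-3\delta$ whose center has modulus between $1-\delta$ and $s+1$. The logarithm has bounded oscillation on such discs. Since $\Gamma$ is connected, $x_{j+1}$ oscillates on it by $O(1/m)$. ∎

For the rest of this section $Y$ has Property $LS_n$.

**LEMMA 3.3.** *Every submersion from a closed polydisc in $\mathbb C^n$ to $Y$ is extendable.*

*Proof.* We first note that any submersion $f$ is extendable on a small ball around each point of its domain. Indeed, locally $f=h\circ\psi$, with $h$ as in Property $LS_n$ and $\psi$ biholomorphic. On a small ball $\psi$ has convex image, so it is a limit of automorphisms of $\mathbb C^n$ [AL].

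It suffices to enlarge one radius of the polydisc at a time. After rescaling, $f$ is a submersion on $s\overline{\mathbb D}{}^n$, and we must approximate it on $r\overline{\mathbb D}{}^n$ by submersions on $L=r\overline{\mathbb D}{}^{n-1}\times R\overline{\mathbb D}$. Choose $\delta_0>0$ such that every subset of $s\overline{\mathbb D}{}^n$ of diameter less than $\delta_0$ lies in the interior of a ball on which $f$ is extendable.

Divide the unit circle into at least three arcs, each shorter than $\min\{\delta,\delta_0/2\}$. Fix a large $m$. Then fix $R_1>1$ such that the polynomially convex compact set $\hat L=Z_m\cap\{|x_1|\le R_1\}$ contains $\phi_m(L)$. Let $S\subset\mathbb C$ be the union of $\overline{\mathbb D}$ and the radial segments from the division points to the circle of radius $R_1$.

By Lemma 3.2(a), the map
$$(x_1,\xi_1,\dots,\xi_{n-1})\colon Z_m\cap\{|x_1|\ge1\}\longrightarrow\{|x_1|\ge1\}\times r\overline{\mathbb D}{}^{n-1}$$
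is an unbranched covering. So over each closed annular sector cut out by $S$, the set $\hat L$ consists of finitely many disjoint *sheets*. Each sheet meets $A_*=\hat L\cap\{x_1\in S\}$ in a connected set.

Let $u_*=-\log^+|x_1|$ and
$$\Lambda_*(x)=\bigl(e^{u_*}x_1,\ e^{u_*/m}x_2,\ \dots,\ e^{u_*/m^{n-1}}x_n\bigr).$$
This continuous map is the identity where $|x_1|\le 1$. For $j<n$ it multiplies $\xi_j$ by $e^{u_*/m^{j-1}}\le1$. Hence it sends $A_*$ into $Z_m\cap\{|x_1|\le1\}\subset s\mathbb D^n$. By Lemma 3.2(b), it sends the intersection of $A_*$ with any one sheet to a set of diameter less than $\delta_0$.

By Mergelyan's theorem $u_*$ is a uniform limit on $S$ of polynomials $u$. Take $T$ large, then $u$ very close to $u_*$, and put $\chi(\zeta)=\int_0^\zeta e^{Tu}$. This entire function has no critical points, and it is close to $e^{u_*}\zeta$ on $S$. Therefore
$$\Lambda(x)=\bigl(\chi(x_1),\ e^{u(x_1)/m}x_2,\ \dots,\ e^{u(x_1)/m^{n-1}}x_n\bigr)$$
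is locally biholomorphic on $\mathbb C^n$, and it is as close to $\Lambda_*$ on $A_*$ as we wish.

For small $\tau>0$ set
$$A=\{x\in\hat L:\operatorname{dist}(x_1,S)\le2\tau\},\qquad B=\{x\in\hat L:\operatorname{dist}(x_1,S)\ge\tau\}.$$
Then $f\circ\Lambda$ is a submersion on $A$. The set $B$ is a disjoint union of compact pieces $B_\alpha$, one in each sheet, and $\Lambda(A\cap B_\alpha)$ lies in the interior of a ball on which $f$ is extendable.

Let $F_{\alpha,\nu}$ be submersions on a large ball containing $\Lambda(B_\alpha)$ which converge to $f$ on that small ball. Define $g_\nu=F_{\alpha,\nu}\circ\Lambda$ near $B_\alpha$. Lemma 3.1 gives submersions $f_\nu$ on $\hat L$ which converge to $f\circ\Lambda$ on $A$. The submersions $f_\nu\circ\phi_m$ on $L$ give the required approximation. ∎

*Proof of Theorem 2.1.* Necessity is clear. For sufficiency we prove the following claim.

$(*)$ *For every compact convex polytope $K\subset\mathbb C^n$ and every open $U\supset K$ there is a compact neighborhood $K'\subset U$ of $K$ on which all submersions $U\to Y$ are extendable.*

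Suppose first that $K$ is a product of planar convex sets. It has arbitrarily small neighborhoods $\prod U_j$ with each $U_j\subset\mathbb C$ bounded and convex. A Riemann map $U_j\to\mathbb D$ is a locally uniform limit of noncritical entire functions: approximate the logarithm of its derivative by polynomials and integrate. So $(*)$ follows from Lemma 3.3.

In general we use induction on the real dimension of $K$. In suitable complex affine coordinates the real affine hull of $K$ is $\mathbb C^a\times\mathbb R^b\times\{0\}$. Thus $K$ is cut out of a box in this hull by finitely many half-spaces, and $(*)$ holds for the box. By a second induction, on the number of half-spaces, we may assume that $K=L\cap\{\lambda\le0\}$. Here $L$ is a polytope of the same dimension satisfying $(*)$, and $\lambda$ is a real affine function which is nonconstant on $L$.

The face $K_0=L\cap\{\lambda=0\}$ has smaller dimension. Hence all submersions on $U$ are extendable on a fixed neighborhood $K_0'$ of $K_0$. Put $A=L\cap\{\lambda\le\tau\}$ and $B=L\cap\{\lambda\ge0\}$, with $\tau>0$ so small that $A\subset U$ and $A\cap B\subset\operatorname{int}K_0'$.

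By Lemma 3.1, every submersion on $U$ is a limit, on a fixed neighborhood of $A$, of submersions defined on a fixed neighborhood of $L$. These are all extendable on a fixed smaller neighborhood of $L$. This proves $(*)$.

Every neighborhood of a compact convex set contains a polytope which contains the set. The theorem now follows from [F2, Theorem 2.1]. ∎

## 4. Submersions to Oka manifolds

**LEMMA 4.1.** *Let $B\subset\mathbb C^q$ and $B'\subset\mathbb C^l$ be closed balls, and let $h\colon B\to Y^q$. Suppose that $l$ holomorphic sections of $h^*TY$ span the cokernel of $dh$ at every point. Then the map $(z,w)\mapsto h(z)$ is a uniform limit on $B\times B'$ of submersions.*

*Proof.* A local spray $H$ around $h$ trivializes $h^*TY$. In this trivialization $dh$ is a $q\times q$ matrix $J(z)$, and the sections form a $q\times l$ matrix $\Theta(z)$. The matrix $(J\,|\,\Theta)$ has rank $q$. The differential of $H(z,\epsilon\Theta(z)w)$ has the form $(J+O(\epsilon)\,|\,\epsilon(\Theta+O(\epsilon)))$, so it is surjective on $B\times B'$ for small $\epsilon\ne0$. ∎

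We need the estimate of Forster and Ramspott ([FR]; see also [Fo]). *Let $\mathcal F$ be a coherent sheaf on a Stein manifold, and let $\Sigma_j$ be the set of points whose stalk needs at least $j$ generators. Then $\mathcal F$ is generated by $l$ global sections provided that*
$$j+\lfloor\tfrac12\dim\Sigma_j\rfloor\le l\quad\text{whenever } j\ge1\text{ and }\Sigma_j\neq\emptyset. \tag{4.1}$$
The condition comes from the fact that the surjective $j\times l$ matrices form a $2(l-j)$-connected homogeneous space.

*Proof of Theorem 2.3.* Put $l=n-q$, so that $2l\ge q$. Given $y\in Y$, the Oka property provides an entire map $h\colon\mathbb C^q\to Y$ with $h(0)=y$ and $dh_0$ invertible [F3]. We show that $(z,w)\mapsto h(z)$ is a limit of submersions on any product of balls $B\times B'$. This gives $LS_n$.

Let $H$ be a local spray around $h$ over a larger ball. Consider $h_a(z)=H(z,a_0+a_1z)$, where $a_0$ is a small vector and $a_1$ a small matrix. The one-jet of $h_a$ at any point depends submersively on $a$. So for generic $a$ the set where $dh_a$ has corank at least $j$ has dimension at most $q-j^2$.

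For $j=1$ the left side of (4.1) is at most $\lfloor(q+1)/2\rfloor\le l$. For $j\ge2$ it is at most $q/2\le l$. Thus the cokernel sheaf of $dh_a$ has $l$ generators on an open ball containing $B$. They lift to sections of $h_a^*TY$ by Cartan's Theorem B. Apply Lemma 4.1 and let $a\to0$. ∎

## 5. Blowing down hypersurfaces

From now on $q\ge2$ and $0\le k<q/2$ are fixed. We use Brody's lemma [Br] in the following form. If a compact subset $Q$ of a complex manifold contains no nonconstant entire curve, then neither does some neighborhood of $Q$, and the maps from a ball into $Q$ form a compact family.

**LEMMA 5.1.** *There exist*

- *a closed smooth hypersurface $E_0\subset\mathbb D^q$ and a compact connected set $N\subset E_0$;*
- *a manifold $V$ of dimension $q-2$ without nonconstant entire curves;*
- *a holomorphic vector bundle $W\to V$ of rank two, with a function $t\colon W\to\mathbb C$ which is linear and nonzero on every fiber;*
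- *a biholomorphic map $\iota$ of $E_0$ onto an open subset of $\{t=1\}$,*

*with the following properties, where $\mathcal K\subset TE_0$ is the line bundle tangent to the fibers of $E_0\to V$.*

*(i) $E_0$ contains no disc parallel to the $x_1$-axis.*

*(ii) $\mathcal K$ is generated by $k+1$ holomorphic sections.*

*(iii) $\mathcal K|_N$ is not generated by $k$ continuous sections.*

*Proof.* If $k=0$, take $E_0=\{x_1=0\}$, $N=\{0\}$, $V=\mathbb D^{q-2}$, $W=V\times\mathbb C^2$ and $\iota(x)=(x_3,\dots,x_q;1,x_2)$. For $k\ge1$ it suffices to treat $q=2k+1$, since we can multiply $E_0$, $V$ and $W$ by a polydisc.

*The line bundle.* Let $N=S_1\times\dots\times S_k$ be a product of compact Riemann surfaces of genus at least two. Let $e_i\in H^2(N;\mathbb Z)$ be the first Chern class of $TS_i$, so that $e_i^2=0$. For $\ell=\sum a_ie_i$ we have
$$\prod_{i=1}^k(e_i-\ell)=P(a)\,e_1\cdots e_k,\qquad P(a)=\sum_{I\subset\{1,\dots,k\}}(-1)^{|I|}\,|I|!\,\prod_{i\in I}a_i .$$
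The polynomial $P$ is affine in $a_1$, and $P(a_1,0,\dots,0)=1-a_1$. Hence it has a rational zero with all $a_i\neq0$. Choose the genera so that $\ell$ is an integral class, and let $\mathcal M$ be a smooth complex line bundle with $c_1(\mathcal M)=\ell$.

The top Chern class of $TN\otimes\mathcal M^{-1}$ vanishes, so $\mathcal M$ embeds in $TN$. Moreover
$$\ell^k=k!\,a_1\cdots a_k\,e_1\cdots e_k\ne0 .$$
After approximation and conjugation we obtain a real analytic line subbundle $\mathcal K\subset T^{0,1}N$ with $c_1(\mathcal K)^k\ne0$. A line bundle generated by $k$ sections is pulled back from $\mathbb{CP}^{k-1}$. This proves (iii).

*The manifold $V$.* Since $\mathcal K\cap\overline{\mathcal K}=0$ and $\mathcal K$ has rank one, it is a real analytic CR structure on $N$. By Andreotti and Fredricks [AF], $N$ embeds as a generic real analytic submanifold of a complex manifold $V$ of dimension $2k-1$, with $\mathbb CTN\cap T^{0,1}V=\mathcal K$.

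An entire curve in $V$ with image in $N$ is holomorphic as a map to $S_1\times\dots\times S_k$, and is therefore constant. By Brody's lemma we may shrink $V$ so that it contains no nonconstant entire curve.

*The hypersurface.* The manifold $N$ embeds in $\mathbb R^{2k+1}$. Indeed, if $N'\subset\mathbb R^{a}$ is a closed hypersurface, then $N'\times\mathbb R$ embeds in $\mathbb R^a$, and so $N'\times S_i\subset N'\times\mathbb R^3$ embeds in $\mathbb R^{a+2}$. Choose a real analytic embedding of $N$ in $(-1,1)^q$, and let $E\subset\mathbb C^q$ be its complexification. We shall shrink $E$ around $N$ several times.

The inclusion $N\to V$ extends to a holomorphic submersion $\pi\colon E\to V$ whose kernel along $N$ is $\mathcal K$. A real analytic volume form on $N$ extends to a holomorphic volume form $\omega$ on $E$.

Near each point of $N$ choose coordinates $(v,u)$ on $E$ such that $\pi=v$ and $\omega=du\wedge dv_1\wedge\dots\wedge dv_{q-2}$. Two such functions $u$ are related by $u'=\alpha(v)u+\beta(v)$. Near $N\subset V$, the transition maps
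$$(t,w)\mapsto(t,\ \alpha w+\beta t)$$
define the bundle $W$ and the function $t$. The formula $\iota(v,u)=(v;1,u)$ defines a local biholomorphism into $\{t=1\}$. It is injective on $N$, and hence near $N$.

A compact real analytic hypersurface in $\mathbb R^q$ contains no line segment. By the Weierstrass preparation theorem, $E$ contains no disc parallel to the $x_1$-axis near $N$.

Let $U\subset\mathbb C$ be a thin convex neighborhood of $[-1,1]$. The component $E_0$ of $E\cap U^q$ containing $N$ is closed in $U^q$, and it lies in any prescribed neighborhood of $N$. Applying a Riemann map in each coordinate places it in $\mathbb D^q$ and preserves (i). Finally, $E_0$ is Stein of dimension $2k$, so (ii) follows from (4.1). ∎

The next lemma makes $N$ tiny while keeping the hypersurface closed.

**LEMMA 5.2.** *For every $R>1$ there is a closed smooth hypersurface $E\subset R\mathbb D^q$, contained in $\{|x_1|<1\}$, and a biholomorphic map of $E$ onto a neighborhood of $N$ in $E_0$ under which $N$ corresponds to a subset of $\mathbb D^q$.*

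*Proof.* We enlarge the radii one at a time. Suppose that $E\supset N$ is closed in an open polydisc and contains no disc parallel to the $x_1$-axis. Rescale the polydisc to $s\mathbb D^q$, where $r<1<s$ are so close to $1$ that $N\subset r\mathbb D^q$. Let $L=r\mathbb D^{q-1}\times R'\mathbb D$ with $R'>s$. For large $m$, let $E'$ be the component of $\phi_m^{-1}(E)\cap L$ which contains $\phi_m^{-1}(N)$.

Fix $s'\in(1,s)$. We claim that $|x_1|<s'$ on $\phi_m(E')$ for large $m$. If not, then for a sequence $m\to\infty$ there are paths in $E\cap Z_m\cap\{1\le|x_1|\le s'\}$ whose $x_1$-projections have diameter $\min\{\delta,s'-1\}$. By Lemma 3.2, a subsequence converges to a nondegenerate continuum in $s\mathbb D^q$ lying on a line parallel to the $x_1$-axis. This continuum is contained in $E$, so $E$ contains a disc on that line, a contradiction.

By the claim and Lemma 3.2(a), $\phi_m(E')$ is relatively compact in $s\mathbb D^q$. Hence $E'$ is closed in $L$. It lies in $\{|\xi_q|<s\}$, and so it contains no disc parallel to the last axis. That axis can therefore play the role of the $x_1$-axis in the next step.

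In this step the other radii shrink, and $N$ moves, by arbitrarily little. Enlarging the radii in the order $q,q-1,\dots,1$ proves the lemma. ∎

*The surgery.* Write points of $\mathbb C^q$ as $(z,v)\in\mathbb C\times\mathbb C^{q-1}$, and put $\Omega^+=\{\|v\|<|z|+3\}$. Let $b\Subset\Omega^+$ be a polydisc with equal radii. Let $\Delta$ be the disc concentric with $z(b)$ and of twice its radius, and set $C=\Omega^+\cap\{z\in\Delta\}$.

By Lemma 5.2 and a dilation, there is a closed smooth hypersurface $E$ in a polydisc containing $\overline C$ which lies over $z(b)$ and is identified with an open subset of $E_0$ in such a way that $N\subset b$.

Let $p$ be a defining function of $E$, and let $\varrho$ be a holomorphic retraction of a neighborhood of $E$ onto $E$. Multiply $p$ by a large constant. We may then assume that $T=\{x\in C:|p(x)|\le1\}$ lies over a closed disc $\Delta'\subset\Delta$ and that $(\varrho,p)$ is biholomorphic near $T$. Define
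$$\mu(x)=p(x)\,\iota(\varrho(x))\in W,\qquad x\in T .$$
In local coordinates this map is $(v,u,t)\mapsto(v;t,tu)$. It is biholomorphic off $E$, and its Jacobian vanishes to first order on $E$. The cokernel of $d\mu$ is the line bundle $W/\mathbb C\iota\cong\ker t\cong\mathcal K$ on $E$.

Glue $\Omega^+\setminus E$ to $O=\{|t|<1\}\subset W$ by identifying $x\in T$ with $\mu(x)$ whenever $0<|p(x)|<1$. The result is Hausdorff. Indeed, a boundary point of the gluing region in $\Omega^+\setminus E$ has $|p|=1$, while $t\circ\mu=p$ and $|t|<1$ on $O$.

We obtain a complex manifold and a map from $\Omega^+$ into it, again denoted $\mu$. We call this the *surgery at $b$*. We regard $O$ as lying over $\Delta'$. Nothing changes over $\mathbb C\setminus\Delta'$, so surgeries over disjoint discs can be performed simultaneously.

Call a map $g$ between $q$-dimensional manifolds *$k$-regular* if $k$ continuous sections of the pulled-back tangent bundle span the cokernel of $dg$ at every point. The restriction of a submersion on $\mathbb C^n$, $n\le q+k$, to a $q$-dimensional linear subspace is $k$-regular: use the derivatives in the complementary directions.

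**LEMMA 5.3.** *Let $M$ be obtained from $\Omega^+$ by finitely many surgeries over disjoint discs.*

*(a) No compact subset of $M$ contains a nonconstant entire curve.*

*(b) If $b$ is one of the polydiscs, then no map $b\to M$ sufficiently uniformly close to $\mu$ is $k$-regular.*

*Proof.* (a) Let $\gamma$ be an entire curve with relatively compact image. Let $G$ be the Green function with pole at infinity for the complement of the discs $\Delta'$, extended by zero. Then $G(z)$ defines a continuous plurisubharmonic function on $M$, which must be constant along $\gamma$. If the constant is positive, $\gamma$ is a bounded curve in $\mathbb C^q$, and so it is constant.

Otherwise $\gamma$ lies over a single disc $\Delta'$. The function $p$ extends to $O$ as $t$, and $p\circ\gamma$ is constant. If $|p\circ\gamma|\ge1$, we again have a bounded curve in $\mathbb C^q$. If $|p\circ\gamma|<1$, then $\gamma$ lies in $O$. Its projection to $V$ is constant, so $\gamma$ is a bounded curve in a fiber of $W$. In both cases $\gamma$ is constant.

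(b) Let $\varphi$ be close to $\mu$. Near $N$, the critical set of $\varphi$ is the graph of a small function on $E$ in the coordinates $(\varrho,p)$, and $d\varphi$ has corank one there. Over the part of this graph lying above $N$, the cokernel of $d\varphi$ is a line bundle close to the cokernel of $d\mu$ along $N$. It is therefore isomorphic to $\mathcal K|_N$. Now apply Lemma 5.1(iii). ∎

## 6. Construction of Oka manifolds with few submersions

*1. A Fatou–Bieberbach domain.* For $d\ge1$ consider the automorphism
$$(z,v)\mapsto\bigl(v_d/4,\ v_1^2+z/4,\ v_2^2+v_1/4,\ \dots,\ v_d^2+v_{d-1}/4\bigr)$$
of $\mathbb C^{1+d}$. The origin is an attracting fixed point, and its basin $\Omega_{1+d}$ is biholomorphic to $\mathbb C^{1+d}$ [RR]. The set $\{\|v\|\ge\max(2,|z|)\}$ is mapped into itself. Hence
$$\Omega_{1+d}\subset\{\|v\|<\max(2,|z|)\}. \tag{6.1}$$
Put $\Omega=\Omega_q$. Then $\overline\Omega\subset\Omega^+$, and $\overline\Omega$ is compact over each closed disc in the $z$-plane.

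*2. Placing the surgeries.* Let $r_j=2-1/j$. We construct manifolds $M_j$ and compact sets $Q_j\subset M_j$, beginning with $M_1=\Omega^+$ and $Q_1=\overline\Omega\cap\{|z|\le1\}$.

The manifold $M_{j+1}$ will be obtained from $M_j$ by finitely many surgeries over discs with disjoint closures in the annulus $j<|z|<j+1$. Let $\kappa\colon M_j\to M_{j+1}$ be the resulting map, and let
$$Q_j^*=Q_j\cup\bigl(\overline\Omega\cap\{j\le|z|\le j+1\}\bigr)\subset M_j .$$
For small $\epsilon>0$, let $Q_{j+1}(\epsilon)$ be the union of $\kappa(Q_j^*)$ and the closed $\epsilon$-neighborhoods of the compact sets $\mu(E\cap\overline\Omega)$ in the new pieces $O$. We shall take $Q_{j+1}=Q_{j+1}(\epsilon)$ for a suitable $\epsilon$.

No surgery takes place near $z=0$ or near the circles of integer radius. Call a map $g$ on a ball in $\mathbb C^q$ *$j$-normalized* if $g(0)$ lies over $|z|=i$ for some $i\in\{0,\dots,j-1\}$ and $|\det dg_0|\ge1$.

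**PROPOSITION 6.1.** *The surgeries and the number $\epsilon$ can be chosen such that every $k$-regular $j$-normalized map $g\colon r_{j+1}\mathbb B^q\to Q_{j+1}$ satisfies $g(r_j\mathbb B^q)\subset Q_j$.*

*Proof.* Let $\mathcal G$ be the family of all $j$-normalized maps $g\colon r_{j+1}\mathbb B^q\to Q_j^*\subset M_j$ such that $g(r_j\overline{\mathbb B}{}^q)$ contains a point over $\{|z|\ge j\}$. By Lemma 5.3(a) and Brody's lemma, $\mathcal G$ is compact.

Each $g\in\mathcal G$ is generically locally biholomorphic, and it takes a value over $|z|=j$. Near a preimage of that value, $z\circ g$ is an open map. So $g$ has a holomorphic right inverse on some small polydisc over the open annulus, and the same polydisc serves for all nearby members of $\mathcal G$.

By compactness there are finitely many polydiscs $b_1,\dots,b_l$ such that every member of $\mathcal G$ has a right inverse on one of them. After passing to smaller polydiscs, we may assume that the associated discs $\Delta$ have disjoint closures in the annulus. Perform the surgeries at $b_1,\dots,b_l$.

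Suppose that no $\epsilon$ works. Then there are $\epsilon_\nu\to0$ and $k$-regular $j$-normalized maps $g_\nu\colon r_{j+1}\mathbb B^q\to Q_{j+1}(\epsilon_\nu)$ such that $g_\nu(r_j\mathbb B^q)$ contains a point over $\{|z|\ge j\}$. By Lemma 5.3(a), a subsequence converges to a $j$-normalized map $g$ with values in $\kappa(Q_j^*)$.

Let $Z$ be the preimage under $g$ of the hypersurfaces $\{t=0\}$ in the new pieces $O$. This is a closed analytic set which does not contain $0$. Off $Z$, the map $\tilde g=\kappa^{-1}\circ g$ is holomorphic with values in $Q_j^*$. Near $Z$ it is a bounded map to $\mathbb C^q$, so it extends across $Z$ by Riemann's theorem. Thus $g=\kappa\circ\tilde g$ with $\tilde g\in\mathcal G$.

Let $\lambda$ be a right inverse of $\tilde g$ on some $b_i$. The maps $g_\nu\circ\lambda$ are $k$-regular, and they converge to $\kappa=\mu$ locally uniformly on $b_i$. The proof of Lemma 5.3(b) uses only a neighborhood of $N$, so this is a contradiction. ∎

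*3. The manifold $Y$.* Let $M$ be the result of all the surgeries, and let $\mu\colon\Omega^+\to M$ be the resulting map. From now on $E$ denotes the union of all the hypersurfaces. The set $Q=\bigcup Q_j$ contains $\mu(\Omega)$ in its interior, and every compact subset of $Q$ lies in some $Q_j$. The map $\mu$ sends $\Omega\setminus E$ biholomorphically onto a connected open set $U$.

Let $Y$ be the union of the images of all closed holomorphic discs in $\operatorname{int}Q$ whose boundary lies in $U$. Local sprays around these discs show that $Y$ is open. Constant discs, and small discs transverse to $E$, show that $Y\supset\mu(\Omega)$. Clearly $Y$ is connected. After a reparametrization, every point of $Y$ is the center of such a disc, and that disc lies in $Y$.

*Proof of Theorem 2.4(a).* Let $F\colon\mathbb C^n\to Y$ be a submersion with $q\le n\le q+k$. By Lemma 5.3(a) its image is not contained in any $Q_j$. So the image meets the part of $M$ over some circle $|z|=i$ with $i\in\mathbb N$. We may assume that $F(0)$ lies there, and that the restriction of $F$ to $\mathbb C^q\times\{0\}$ is locally biholomorphic at $0$.

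For large $R$, the map $g_R(x)=F(Rx,0)$ is $k$-regular and is $j$-normalized for every $j>i$. The compact set $g_R(2\overline{\mathbb B}{}^q)$ lies in some $Q_l$. Applying Proposition 6.1 for $j=l-1,l-2,\dots,i+1$ gives $g_R(\mathbb B^q)\subset Q_{i+1}$. Since $R$ is arbitrary, $F(\mathbb C^q\times\{0\})\subset Q_{i+1}$. This contradicts Lemma 5.3(a). ∎

*Proof of Theorem 2.4(b).* Let $n=q+k+1$, and identify $\Omega$ with $\mathbb C^q$. The cokernel sheaf of $d\mu$ on $\Omega$ is the line bundle $\mathcal K$ on the closed hypersurface $E\cap\Omega$. By Lemma 5.1(ii) and Cartan's Theorem B, it is spanned by $k+1$ sections of $\mu^*TY$. Let $\mathrm{pr}\colon\mathbb C^n\to\mathbb C^q$ be the projection. By Lemma 4.1,

$(**)$ *$\mu\circ\mathrm{pr}$ is a uniform limit, on every ball in $\mathbb C^n$, of submersions to $Y$.*

Fix $y\in Y$. Choose a disc $\gamma\colon2\overline{\mathbb D}\to Y$ with $\gamma(0)=y$ and with boundary in $U$. Take a local spray around $\gamma$, rescale its parameter, and add $k$ dummy variables. This gives a submersion
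$$H(\zeta,w)\colon\ 2\overline{\mathbb D}\times2\overline{\mathbb D}{}^{n-1}\to Y,\qquad H(0,0)=y,$$
whose derivative in $(w_1,\dots,w_q)$ is invertible. We may assume that $H$ maps the set $K=\{a\le|\zeta|\le2\}\times2\overline{\mathbb D}{}^{n-1}$ into $U$ for some $a\in(0,2)$. The map
$$\Psi=(\mu^{-1}\circ H,\ \zeta,\ w_{q+1},\dots,w_{q+k})$$
to $\mathbb C^n$ is locally biholomorphic near $K$, and $H=\mu\circ\mathrm{pr}\circ\Psi$ there.

The set $K$ has a basis of holomorphically convex compact neighborhoods which are deformation retracts of $\mathbb C^*\times\mathbb C^{n-1}$. By Corollary 2.2 the homotopy principle holds for the target $\mathbb C^n$ in dimension $n$. So $\Psi$ is a uniform limit near $K$ of locally biholomorphic maps $\Psi_\nu\colon\mathbb C^*\times\mathbb C^{n-1}\to\mathbb C^n$.

Let $\phi=(\phi_1,\dots,\phi_n)\colon\mathbb C^n\to\Omega_n$ be biholomorphic, with $\phi(0)=0$. Given a large closed ball $L$, put
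$$A=L\cap\{|\phi_1|\le2\},\qquad B=L\cap\{|\phi_1|\ge a\}.$$
By (6.1), $H\circ\phi$ is a submersion on $A$, and $\phi(A\cap B)\subset K$.

By $(**)$ we can choose submersions $\mu_\nu$, on sufficiently large balls, such that the submersions $g_\nu=\mu_\nu\circ\Psi_\nu\circ\phi$ are defined on a fixed neighborhood of $B$ and converge to $H\circ\phi$ near $A\cap B$. Lemma 3.1 gives submersions $L\to Y$ which converge to $H\circ\phi$ on $A$.

The set $A$ contains a ball around $0$ which does not depend on $L$, and $H\circ\phi(0)=y$. Hence $Y$ has Property $LS_n$. ∎

*Remark.* The failure is not special to the source $\mathbb C^n$. Let $q\le n\le q+k$, and let $F\colon2\overline{\mathbb B}{}^n\to Y$ be a submersion with $F(0)=\mu(0)$. If a $q\times q$ minor of $dF_0$ has modulus at least one, then Proposition 6.1 shows that $F$ maps the corresponding unit $q$-ball into the bounded set $Q_1\subset\mathbb C^q$. So all these minors are bounded by a constant independent of $F$. A submersion on a tiny ball with a larger minor therefore cannot be approximated by submersions on $2\overline{\mathbb B}{}^n$. Consequently, approximation fails on every Stein $n$-manifold $X$ which admits a surjective bundle map $TX\to X\times\mathbb C^q$.
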